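\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\pp}{\mathsf p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\bf Anomalous waves of the periodic focusing NLS equation for all times,\\ with the optimal error}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Grinevich and Santini described the evolution of a generic periodic perturbation, of size $\eps$, of the unstable background of the focusing Nonlinear Schr\"odinger (NLS) equation by a sequence of Akhmediev multi-breathers. Their description concerns a finite time interval, and is obtained by closing the stable spectral gaps. We prove that a description of this kind holds for the true solution on the whole time axis, for every period $L$ and every small perturbation in $L^2$, once finitely many constants are slightly corrected. The error is $O(\eps)$ if $L/\pi$ is not an integer and $O(\sqrt\eps)$ if it is, and both orders are optimal. For generic periods and generic data of zero average, the uncorrected elementary constants give the error $O(\eps+\eps|t|/|\log\eps|)$, and an example shows that this growth does occur. For perturbations in $H^1$ all the estimates hold pointwise.
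\end{abstract}

\section{Introduction}

The focusing NLS equation
\begin{equation}\label{nls}
iu_t+u_{xx}+2|u|^2u=0
\end{equation}
governs the envelope of weakly nonlinear wave trains in deep water and in Kerr media. Its background solution $e^{2it}$ is unstable to perturbations with wave numbers $0<|k|<2$. The structures of order one produced by this instability are called anomalous waves (AWs). Their exact $x$-periodic models are the Akhmediev breather \cite{AEK} and its multi-mode versions \cite{IRS}. We study the Cauchy problem with data of period $L$,
\begin{equation}\label{data}
u(x,0)=1+\eps v(x),\quad v=\sum_{n\in\ZZ}c_ne^{ik_nx},\quad k_n=\frac{2\pi n}{L},\quad \|v\|\le1,
\end{equation}
where $\|v\|^2=L^{-1}\int_0^L|v|^2dx$.

The finite gap method was first applied to this problem by Tracy and Chen \cite{TC}. Grinevich and Santini found elementary formulas for the recurrence of AWs, first for one unstable mode \cite{GS1,GS2}, and then for any finite number of them \cite[Theorem 2]{GS}. For smooth generic $v$ with $c_0=0$, and $L/\pi\notin\ZZ$, the latter theorem divides a finite interval $[0,T_0]$ into subintervals, and approximates $u$ on each of them by a multi-breather, up to $O(\eps^\pp)$, $0<\pp\le1$. The derivation replaces the spectral curve by one of finite genus. It does not estimate the effect of this replacement on the unstable dynamics, nor say how large $T_0$ may be in terms of $\eps$. This leading order theory has since been extended to perturbed and multidimensional equations \cite{CGS,CS}.

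The closest rigorous results known to us are qualitative. Li and McLaughlin \cite{LM} studied the homoclinic structure of the isospectral sets by Darboux transformations. Alejo, Fanelli and Mu\~noz \cite{AFM} proved that an individual Akhmediev breather is unstable. Kappeler and Topalov constructed Birkhoff coordinates, and so proved almost periodicity, near the isospectral set of any potential with simple periodic spectrum \cite{KT1}. They also showed that gauge invariant local Birkhoff coordinates do not exist near the unstable background \cite{KT2}. We know of no earlier error bound for the recurrence that is uniform in time.

In this paper we prove such a bound, of optimal order, with no assumption on $L$ or on $v$ beyond (\ref{data}). The proof has three steps.

\textbf{Step 1. Local normal forms.} No gap is closed. Near each unstable point of the spectrum, the monodromy matrix is conjugated exactly to a multiple of a matrix polynomial of degree one. If $L/\pi\in\ZZ$, there is also a point where the degree is two.

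\textbf{Step 2. Exact frequencies.} A scalar linear problem on infinitely many circles gives the quasienergy, and one multiplier for each unstable mode. These functions absorb everything that grows with time.

\textbf{Step 3. Comparison with a breather.} The normalized Bloch matrix of $u$, divided by the Darboux matrix of a multi-breather, has jumps on these circles that are small uniformly in $t$.

Steps 2 and 3 adapt the $g$-function and the small norm argument of the nonlinear steepest descent method \cite{DZ,DVZ}. The multipliers play the role that the quasi-periodicity of the theta function has in \cite{GS}. Other Riemann--Hilbert formulations of periodic problems are given in \cite{MN,FL}. The shape of the approximation and the leading values of its constants are due to Grinevich and Santini.

Section 2 states the results. Sections 3 and 4 contain the spectral theory that we need. Steps 1 and 2 are carried out in Section 5, and Step 3 in Section 6. In Section 7 we deduce the elementary formulas and prove the lower bounds.

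\section{Results}

The statements use the following objects.

\medskip\noindent
1. The number $N\ge0$ of integers $j\ge1$ with $\pi j<L$ and, for $1\le j,k\le N$,
\[
\phi_j=\arccos\frac{\pi j}{L},\quad \lambda_j=i\sin\phi_j,\quad \mu_j=\cos\phi_j,\quad \sigma_j=2\sin2\phi_j,
\]
\[
\alpha_j=e^{-i\phi_j}\overline{c_j}-e^{i\phi_j}c_{-j},\qquad
\beta_j=e^{i\phi_j}\overline{c_{-j}}-e^{-i\phi_j}c_j,
\]
\[
\xi^0_j=\frac{2\eps\alpha_j}{\sigma_j^2},\qquad \eta^0_j=\frac{2\eps\beta_j}{\sigma_j^2},\qquad
\Theta_{jk}=\frac{\sin(\phi_j-\phi_k)}{\sin(\phi_j+\phi_k)}\quad(j\ne k).
\]
2. Two small parameters. We call $L$ \emph{critical} if $L/\pi\in\ZZ$, and put
\[
\eps_1=\begin{cases}\eps,&L\text{ not critical},\\ \sqrt\eps,&L\text{ critical},\end{cases}
\qquad \eps_2=\eps|c_0|+\eps_1^2\le2\eps .
\]
3. The breather profiles $\cA(x;\zeta)$, $\zeta\in(\CC\cup\{\infty\})^N$. Let
\[
\psi_j=\binom{1}{e^{i\phi_j}}+\zeta_je^{-ik_jx}\binom{-e^{i\phi_j}}{1},
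\]
considered up to a scalar factor. Define recursively $P_j$ as the orthogonal projection onto $(T_{j-1}\cdots T_1)(\lambda_j)\psi_j$, and
\begin{equation}\label{darboux}
T_j(\lambda)=I-\frac{2\lambda_jP_j}{\lambda+\lambda_j},\quad T=T_N\cdots T_1,\quad
\cA=1-4\sum_{j=1}^N\lambda_j(P_j)_{12}.
\end{equation}
The function $\cA$ is smooth on the compact manifold $(\RR/L\ZZ)\times(\CC\cup\{\infty\})^N$. This is the classical Darboux construction \cite{MS}, and $e^{2it}\cA(x;(\zeta_je^{\sigma_jt})_j)$ is the exact $N$-breather of Akhmediev type. A mode with $\zeta_j\in\{0,\infty\}$ is absent from it, apart from constant shifts. For $N=1$,
\begin{equation}\label{akh}
\cA(x;-ie^{y+ik_1x_0})=\frac{\cosh(y+2i\phi_1)+\sin\phi_1\cos k_1(x-x_0)}{\cosh y-\sin\phi_1\cos k_1(x-x_0)}.
\end{equation}
We denote by $\mathcal M$ the set of all functions $e^{i\vartheta}\cA(\cdot;\zeta)$, $\vartheta\in\RR$.

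\medskip\noindent
4. For real constants $\Omega_0,\tilde\phi_j$ and complex constants $\Omega_j,\tilde\Theta_{jk},\xi_j,\eta_j$, the functions of $t\in\RR$ and $m\in\ZZ^N$
\begin{equation}\label{param}
\begin{split}
\zeta_j(t,m)&=\xi_j^{m_j+1}\eta_j^{m_j}e^{\Omega_jt}\prod_{k\ne j}\Theta_{jk}\tilde\Theta_{jk}^{2m_k},\\
\vartheta(t,m)&=\Omega_0t+\sum_j(2\phi_j+4m_j\tilde\phi_j).
\end{split}
\end{equation}
The integer $m_j$ counts the appearances of the $j$-th mode. We call this mode \emph{recurrent} if $\xi_j\eta_j\neq0$. For the other modes $m_j$ is always frozen: $m_j=0$ if $\eta_j=0$, and $m_j=-1$ if $\xi_j=0\ne\eta_j$, with $0^0=1$.

\medskip\noindent
5. The counter $m(t)$. The equations $\log|\zeta_j(t,m)|=0$, for the recurrent $j$, form a linear system for the unfrozen components of $m$. We solve it over $\RR$ and round each component to a nearest integer.

\begin{theorem}\label{t1}
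For every $L>0$ there are $\eps_0,C>0$ with the following property. For every $0<\eps\le\eps_0$ and every $v$ with $\|v\|\le1$ there are constants as in item 4, with
\begin{equation}\label{const}
\begin{gathered}
|\Omega_0-2|+|\Omega_j-\sigma_j|+|\tilde\phi_j-\phi_j|+|\tilde\Theta_{jk}-\Theta_{jk}|\le C\eps_2,\\
|\xi_j-\xi_j^0|+|\eta_j-\eta_j^0|\le C\eps^2,
\end{gathered}
\end{equation}
such that $m(t)$ is well defined and the solution of (\ref{nls}), (\ref{data}) satisfies
\begin{equation}\label{main}
\sup_{t\in\RR}\big\|u(\cdot,t)-e^{i\vartheta(t,m(t))}\cA\big(\cdot;\zeta(t,m(t))\big)\big\|\le C\eps_1 .
\end{equation}
If $v\in H^1$, then (\ref{main}) also holds in the supremum norm, with a constant depending on $L$ and on a bound for $\|v\|_{H^1}$.
\end{theorem}

\begin{remark}\rm
Thus the infinitely many stable modes have only one cumulative effect on the AWs: they shift the finitely many constants in (\ref{const}). For example, if $N=1$ and $\xi_1\eta_1\ne0$, the AWs appear forever at the times of one arithmetic progression, with step $-\log|\xi_1\eta_1|/\Re\Omega_1$.
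\end{remark}

To obtain a formula that is elementary in the data, we replace the constants by their leading values:
\[
\zeta_j^0(t,m)=(\xi_j^0)^{m_j+1}(\eta_j^0)^{m_j}e^{\sigma_jt}\prod_{k\ne j}\Theta_{jk}^{2m_k+1},\quad
\vartheta^0(t,m)=2t+\sum_j(4m_j+2)\phi_j .
\]
The following matrix $\cB$ and vector $w(t)\in\RR^N$ are those of \cite{GS}:
\[
\cB_{jj}=\log|\xi_j^0\eta_j^0|,\quad \cB_{jk}=2\log|\Theta_{jk}|,\quad
(\cB w(t))_j=-\sigma_jt-\tfrac12\log|\alpha_j/\beta_j| .
\]
Let $u^0=e^{i\vartheta^0}\cA(x;\zeta^0)$ with $m_j=\lfloor w_j(t)\rfloor$. For $0<\pp\le1$, let $u^0_\pp$ be obtained from $u^0$ by setting $\zeta_j^0=0$ if $w_j-m_j<(1-\pp)/2$, and $\zeta^0_j=\infty$ if $w_j-m_j>(1+\pp)/2$. On each interval of the partition of \cite{GS}, $u^0_\pp$ is an exact multi-breather made of the modes called $\pp$-visible there. We write it in Darboux form instead of as a ratio of exponential sums.

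\begin{theorem}\label{t2}
Suppose that $|\alpha_j|,|\beta_j|\ge c_*>0$ for all $j$. For $\eps\le\eps_0(L,c_*)$ and all $t\in\RR$,
\[
\|u-u^0\|\le CE(t),\qquad \|u-u^0_\pp\|\le C(E(t)+\eps^\pp),
\]
where $C=C(L,c_*)$ and
\[
E(t)=\eps_1+\Big(\eps_2+\frac{\eps}{|\log\eps|}\Big)|t| .
\]
In particular, if $c_0=0$ and $L$ is not critical, then $u-u^0_\pp=O(\eps^\pp)$ for $|t|=O(\eps^{\pp-1}|\log\eps|)$. If $v\in H^1$, the same holds in the supremum norm, as in Theorem \ref{t1}.
\end{theorem}

\begin{theorem}\label{t3}
{\rm(i)} For every $L$ there are a trigonometric polynomial $v$ with $c_0=0$ and a constant $c>0$ such that $\sup_t\operatorname{dist}_{L^2}(u(\cdot,t),\mathcal M)\ge c\eps_1$ for all small $\eps$.

{\rm(ii)} Let $\pi<L<2\pi$ and $v=\cos k_1x+\cos k_2x$. Define $t_n$ by $w_1(t_n)=n+\frac12$. There are $c,C>0$ such that, for small $\eps$ and all integers $n$ with $C\le n\le c/\eps$,
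\[
\|u(\cdot,t_n)-u^0(\cdot,t_n)\|\ge c\,\eps\,t_n/|\log\eps| .
\]
\end{theorem}

\begin{remark}\rm
By (i), no choice of the parameters $\vartheta,\zeta$ improves the order in (\ref{main}). By (ii), the time scale $\eps^{\pp-1}|\log\eps|$ cannot be enlarged in general, so the correction of the constants in Theorem \ref{t1} is necessary. We do not claim that the estimates are uniform in $L$.
\end{remark}

\section{The periodic problem for the focusing NLS equation}

Equation (\ref{nls}) is globally well posed in $L^2(\RR/L\ZZ)$. The solution at any time depends continuously on the data, its norm is conserved, and smooth data give smooth solutions \cite{B}. We assume that $v$ is smooth until Section \ref{end}. Unless stated otherwise, the constants in $O(\cdot)$ depend only on $L$, and $\eps$ is small.

Equation (\ref{nls}) is the compatibility condition \cite{ZS} of $\Phi_x=U\Phi$, $\Phi_t=V\Phi$, where
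\[
U=-i\lambda J+iQ,\quad V=2\lambda U+i|u|^2J-JQ_x,\quad J=\mat100{-1},\quad Q=\mat0u{\bar u}0 .
\]
Let $\Phi(\lambda;x,t)$ be the solution with $\Phi(\lambda;0,0)=I$. It is entire in $\lambda$. With the notation $F^\dagger(\lambda)=F(\bar\lambda)^*$, we have $\det\Phi=1$ and $\Phi^\dagger\Phi=I$. Put
\[
M(\lambda)=\Phi(\lambda;L,0),\qquad \Delta=\tfrac12\tr M,\qquad\text{so that}\quad \det(M-\Delta I)=1-\Delta^2 .
\]
Since $\Phi(x+L,t)=\Phi(x,t)M$, the monodromy matrix of $u(\cdot,t)$ with base point $x$ is $\Phi M\Phi^{-1}$. By Gronwall's inequality, the monodromy matrix is a Lipschitz function of the potential on bounded subsets of $L^2$, uniformly for bounded $\lambda$.

For the potential $1$ we have $U=iK$, where $K=\mat{-\lambda}11\lambda$. The Darboux theorem \cite{MS} says that $Te^{ixK}$ solves the $x$-equation with the potential $\cA$. From (\ref{darboux}),
\begin{equation}\label{Tprop}
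T(\lambda_j)\psi_j=0,\qquad T^\dagger T=I,\qquad \det T=\prod_j\frac{\lambda-\lambda_j}{\lambda+\lambda_j}.
\end{equation}
Away from the points $\pm\lambda_j$, the matrices $T^{\pm1}$ are bounded and equal to $I+O(1/\lambda)$, uniformly in $x$ and $\zeta$.

\section{Spectral data of the perturbed background}

\subsection{The unperturbed operator}

The spectral curve of the background is $\mu^2=\lambda^2+1$. The operation $\dagger$ is extended to it by $(\lambda,\mu)\mapsto(\bar\lambda,\bar\mu)$. The monodromy matrix is
\[
M_0=\cos(\mu L)I+i\sin(\mu L)S_0,\qquad S_0=K/\mu .
\]
Let $\Lambda$ be the set of zeros of $\sin^2\mu L$. It consists of the simple zeros $\pm i$, the \emph{unstable} double zeros $\pm\lambda_j$, an infinite set $\Lambda_s\subset\RR\setminus\{0\}$ of \emph{stable} double zeros and, only for critical $L$, the fourfold zero $0$.

Fix $r\in(0,1/4)$ so small that the closed discs of radius $4r$ about the points $a\in\Lambda$ are disjoint, and $|\sin\mu L|\le1/2$ on them. Let $D_a$ and $D_a'$ be the open discs of radii $2r$ and $3r$. Let $\Gamma_a=\partial D_a$, oriented counterclockwise, and $\Gamma=\bigcup\Gamma_a$. Let $\cO$ be the complement of the closed discs of radius $r$. We call $D_a'\cap\cO$ the \emph{annulus} at $a$. On $\cO$,
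\begin{equation}\label{sin}
|\sin\mu L|\ge ce^{L|\Im\lambda|}.
\end{equation}
In $D'_a$ we use the branch of $\mu$ with $a\mu(a)>0$ if $a\in\Lambda_s$, and with $\mu(a)>0$ if $a=\pm\lambda_j$ or $a=0$. In these discs
\[
H_0^{-1}S_0H_0=J,\qquad H_0=(e_+,e_-)=\mat1{-\omega}\omega1,\quad \omega=\lambda+\mu,\quad\det H_0=2\mu\omega\ne0 .
\]

\subsection{The perturbed operator}

Put $\delta_a=\sup_{D_a'}|M-M_0|$. We claim that
\begin{equation}\label{l2}
|M-M_0|\le C\eps e^{L|\Im\lambda|},\qquad \sum_a\delta_a^2\le C\eps^2 .
\end{equation}
Expand $e^{i\lambda LJ}M$ in powers of $Q$. A nonzero entry of the $n$-th term is an integral, over $L>x_1>\dots>x_n>0$, of $n$ factors $iu$ or $i\bar u$ times $e^{\pm2i\lambda y}$, where $y=x_1-x_2+\dots\in[0,L]$. Subtract the same term for the potential $1$, and telescope. In each summand use $y$ in place of the variable of the factor $\eps v$ or $\eps\bar v$. By Minkowski's inequality the resulting function of $y$ has $L^2$ norm at most $n\eps C^n/(n-1)!$. Thus $M-M_0$ is the Fourier transform of a function on $[-L,L]$ with $L^2$ norm $O(\eps)$. This gives the first bound. The second follows from Plancherel's theorem on the lines $\Im\lambda=\text{const}\in[-2,2]$ and the mean value inequality.

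The term of $\tr M$ linear in $\eps$ involves only $\int_0^L v\,dx$, because $M_0$ commutes with $e^{ixK}$. Hence, for bounded $\lambda$,
\begin{equation}\label{disc}
\Delta=\cos\mu L+O(\eps|c_0|+\eps^2).
\end{equation}

\textbf{1. The quasimomentum.} By (\ref{sin}) and (\ref{l2}), the equation $\cos pL=\Delta$ has a unique solution $p=\mu+O(\eps)$ on the part of the unperturbed curve over $\cO$. It is holomorphic, odd in $\mu$, and $p^\dagger=p$. Put
\[
S=\frac{M-\Delta I}{i\sin pL}=S_0+O(\eps),\qquad G=\frac{I+SS_0}{\sqrt{2+\tr SS_0}} .
\]
Then $\tr S=0$, $S^2=I$, $S^\dagger=S$, and $G$ is single valued on $\cO$. Using $SS_0+S_0S=(\tr SS_0)I$ and $\tr SS_0=2-\frac12\tr(S-S_0)^2$, we get
\[
SG=GS_0,\qquad \det G=1,\qquad G^\dagger G=I,
\]
and, on the annulus at $a$,
\begin{equation}\label{G}
p-\mu=O(\delta_a),\quad S-S_0=O(\delta_a),\quad G=I+\tfrac12(S-S_0)S_0+O(\delta_a^2).
\end{equation}
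For a scalar $f\ne0$ we write $f^{S}=\frac12(f+f^{-1})I+\frac12(f-f^{-1})S$. This matrix is multiplicative in $f$ and has determinant $1$.

\textbf{2. The branch points.} By Rouch\'e's theorem, $1-\Delta^2$ has as many zeros in $D'_a$ as $\sin^2\mu L$. We define on each annulus a square root $\nu_a$ with these branch points.
\begin{itemize}
\item If $a$ is double, call the zeros $\tau_a\pm\gamma_a$. At each of them $M-\Delta I=i\sin(\mu L)S_0+O(\delta_a)$ is singular, so $|\tau_a-a|+|\gamma_a|=O(\delta_a)$. Put
$\nu_a=\sqrt{(\lambda-\tau_a)^2-\gamma_a^2}=\lambda-\tau_a+O(\delta_a^2)$.
\item If $a=\pm i$, call the zero $\tau_a$, and put $\nu_a=\mu\sqrt{(\lambda-\tau_a)/(\lambda-a)}$.
\item If $a=0$, let $\nu_0\approx\lambda^2$ be the square root of the monic quartic with the four zeros.
\end{itemize}
The power sums of the zeros are integrals of $\lambda^n\,d\log(1-\Delta^2)/2\pi i$ over $\Gamma_a$. So (\ref{disc}) gives
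\begin{equation}\label{centres}
\tau_{\pm i}\mp i,\quad \tau_{\pm\lambda_j}\mp\lambda_j,\quad \nu_0^2-\lambda^4\ =\ O(\eps|c_0|+\eps^2).
\end{equation}
The ratio $\nu_a/\sin pL$ extends to a holomorphic function without zeros on $D_a'$, since its square does. Also $(p-\mu(a))L=\pm\arcsin(\sin pL)$, and $y^{-1}\arcsin y$ is holomorphic in $y^2$ for $|y|<1$. Therefore
\begin{equation}\label{ext}
A_a:=\nu_aS\quad\text{and}\quad (p-\mu(a))/\nu_a\quad\text{extend holomorphically to }D_a' .
\end{equation}
For $a=\lambda_j$ we use the index $j$ in place of $a$.

\textbf{3. The monodromy matrix on $\Lambda$.} At $\lambda=a\in\Lambda\setminus\{\pm i\}$, variation of constants gives $H_0^{-1}MH_0=\cos(\mu L)\Psi(L)$, where $\Psi(0)=I$ and
\begin{equation}\label{Psi}
\Psi'=i\eps B\Psi,\quad
B=\frac1{2\mu}\mat{v+\bar v}{(\omega^{-1}v-\omega\bar v)e^{-2i\mu x}}{(\omega^{-1}\bar v-\omega v)e^{2i\mu x}}{-v-\bar v}.
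\end{equation}
For the pointwise estimates we shall need the consequence
\begin{equation}\label{l1}
\sum_{a\in\Lambda_s}|M_{12}(a)|\le C(L,\|v\|_{H^1})\,\eps .
\end{equation}
In its proof the constants may depend on $\|v\|_{H^1}$. For $a\in\Lambda_s$, $\Psi$ is unitary, $\omega^{\pm1}/\mu$ is bounded, and $B_{11}=O(1/|a|)$. An integration by parts in
\[
\Psi_{12}(x)=i\eps\int_0^x(B_{11}\Psi_{12}+B_{12}\Psi_{22})
\]
gives $\Psi_{12}=O(\eps/|a|)$. Hence $\Psi_{22}'$ and $\Psi_{22}-1$ are $O(\eps/|a|)$. Integrating $B_{12}(\Psi_{22}-1)$ by parts, we now get
\[
\Psi_{12}(L)=i\eps\int_0^LB_{12}+O(\eps a^{-2})=\eps\,O(|c_n|+|c_{-n}|+a^{-2}),\qquad k_n=2\mu(a).
\]
The first column is treated in the same way. As $H_0/\omega$ is antidiagonal up to $O(1/|a|)$, $M_{12}(a)$ obeys the last bound too. Summation gives (\ref{l1}).

\subsection{Behaviour at infinity}\label{inf}

Here $\lambda\to\infty$ in $\cO$, on the sheet $\mu\sim\lambda$. The constants depend on the smooth solution and on a bound for $(x,t)$. They will be used only to identify limits.

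We use the standard asymptotic diagonalization \cite{FT}. The periodic gauge transformation $\mathcal G=I+JQ/(2\lambda)+iQ_x/(4\lambda^2)$ turns $U$ into $-i(\lambda+|u|^2/2\lambda)J+O(\lambda^{-2})$. Hence
\[
\mathcal G^{-1}\Phi M\Phi^{-1}\mathcal G=e^{-iL(\lambda+\|u\|^2/2\lambda)J}+O(\lambda^{-2}e^{L|\Im\lambda|}).
\]
Together with (\ref{sin}), this gives $\delta_a=O(1/|a|)$, $p=\lambda+O(1/\lambda)$, $G\to I$, and
\begin{equation}\label{recon}
\Phi S\Phi^{-1}=-J+Q/\lambda+O(\lambda^{-2}).
\end{equation}
Let $\Pi_\pm=(I\pm S)/2$. By (\ref{recon}), the components $(y_1,y_2)$ of the first column of $\Phi\Pi_-$ satisfy $y_2/y_1=-\bar u/(2\lambda)+O(\lambda^{-2})$. The Lax equations then give $\partial_x\log y_1=-i\lambda+O(1/\lambda)$ and $\partial_t\log y_1=-2i\lambda^2+O(1/\lambda)$. The second column of $\Phi\Pi_+$ is similar. Since $\Pi_\pm$ have rank one,
\begin{equation}\label{bloch}
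e^{\mp i(\lambda x+2\lambda^2t)}\,\Phi\Pi_\pm\to(I\mp J)/2 .
\end{equation}

\section{The spectral curve near the multiple points}

\subsection{The normal form}\label{nf}

Let $a=\lambda_j$ and $l=1$, or let $a=0$ and $l=2$ if $L$ is critical. By (\ref{G}), (\ref{centres}) and the maximum principle,
\[
\tilde A:=H_0^{-1}A_aH_0=(\lambda-a)^lJ+O(\eps)\quad\text{in }D_a'.
\]
We claim that there is a holomorphic $H=H_0(I+O(\eps))$ in $D_a'$ such that
\begin{equation}\label{normal}
\hat A:=H^{-1}A_aH=\mat d{b_+}{b_-}{-d},
\end{equation}
where $b_\pm=O(\eps)$ are polynomials of degree less than $l$, and $d=(\lambda-a)^l+O(\eps)$ is a monic polynomial of degree $l$.

We seek $H=H_0e^Z$ with $Z$ off-diagonal, in the Banach space of bounded holomorphic matrices on $D'_a$. Let $\mathcal P$ be the bounded operator that takes the off-diagonal part, deletes its Taylor terms at $a$ of degree less than $l$, and divides by $(\lambda-a)^l$. At $Z=0$, $\tilde A=(\lambda-a)^lJ$, the expression $\mathcal P(e^{-Z}\tilde Ae^Z)$ vanishes, and its derivative in $Z$ is the invertible map $Z\mapsto[J,Z]$. By the implicit function theorem it has a unique small zero $Z=O(\eps)$. This gives $b_\pm$. Now $d^2=\nu_a^2-b_+b_-$ is a monic polynomial of degree $2l$ with all its zeros in $D_a$. They have even order, because $d$ is holomorphic. So $d$ is a monic polynomial, and the claim follows.

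On the annulus put
\[
s=d+\nu_a,\qquad \hat G=\mat1{-b_+/s}{b_-/s}1,\qquad\text{so that}\quad\hat A\hat G=\nu_a\hat GJ .
\]
Both $GH_0$ and $H\hat G$ conjugate $S$ to $J$. Therefore
\begin{equation}\label{D}
GH_0=H\hat GD,\qquad D=I+O(\eps)\ \text{diagonal}.
\end{equation}

For $a=\lambda_j$ we have $d=\lambda-\tau_j$ and $b_+b_-=-\gamma_j^2$. Hence $s=s_j$ satisfies
\begin{equation}\label{s}
\gamma_j^2/s_j=d-\nu_j,\qquad s_j=s_j^0+O(\eps_2),\qquad s_j^0:=2(\lambda-\lambda_j).
\end{equation}
At $\lambda=\lambda_j$ we have $\omega=e^{i\phi_j}$, $\nu_j/\sin pL=(-1)^j\mu_j/(L\lambda_j)+O(\eps)$, and $\hat A=\tilde A+O(\eps^2)$. So (\ref{Psi}) gives $\hat A(\lambda_j)=\eps\mu_j(L\lambda_j)^{-1}\int_0^LB\,dx+O(\eps^2)$, whence
\begin{equation}\label{bpm}
b_-=\frac{\eps\alpha_j}{2\lambda_j}+O(\eps^2),\qquad b_+=-\frac{\eps\beta_j}{2\lambda_j}+O(\eps^2).
\end{equation}
The resulting leading value of $\gamma_j^2$ is the one found in \cite{GS1,GS}.

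\subsection{The fourfold point}\label{crit}

This subsection is needed only for critical $L$. At $a=0$ the matrix $H_0^\dagger H_0$ is scalar, so $\tilde A^\dagger=\tilde A$. Uniqueness gives $Z^\dagger=-Z$, and hence $\hat A^\dagger=\hat A$. For a suitable real $\tau=O(\eps)$ and $z=\lambda-\tau$, we therefore have
\[
d=z^2+d_0,\qquad b_+=y_1z+y_0,\qquad b_-=\bar y_1z+\bar y_0,
\]
where $d_0\in\RR$ and $d_0,y_0,y_1=O(\eps)$. Let these coefficients evolve in an auxiliary real variable $\theta$ by
\[
y_1'=2iy_0,\qquad y_0'=-2id_0y_1,\qquad d_0'=i(y_1\bar y_0-y_0\bar y_1).
\]
This is the Lax equation $\hat A'=i[\hat B,\hat A]$ with $\hat B=\mat z{y_1}{\bar y_1}{-z}$. So $\hat A(\theta)=\Xi\hat A(0)\Xi^{-1}$, where the solution of $\Xi'=i\hat B\Xi$, $\Xi(0)=I$, is entire in $\lambda$. Put $g=|y_1|^2$. The coefficients of $\nu_0^2=z^4+n_2z^2+n_1z+n_0$ are conserved, and
\[
n_2=2d_0+g=O(\eps),\quad n_1=2\Re(y_1\bar y_0)=O(\eps^2),\quad n_0=d_0^2+|y_0|^2=O(\eps^2).
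\]
Thus the flow is global, and $d_0,y_0,g=O(\eps)$ for all $\theta$. In particular $\hat G(\theta)=I+O(\sqrt\eps)$ on the annulus. We claim that there is a function $\ell_*=\ell_*^\dagger=\lambda+O(\eps)$, holomorphic on the annulus, such that
\begin{equation}\label{floq}
\Xi(\theta)\hat G(0)e^{-i\theta\ell_*J}=I+O(\sqrt\eps)\qquad\text{for all }\theta\in\RR .
\end{equation}

The columns of $\Xi(\theta)\hat G(0)$ are eigenvectors of $\hat A(\theta)$, so this matrix equals $\hat G(\theta)\diag(f_1,f_2)$. Taking determinants gives $f_1f_2=1+O(\eps)$. The equation for $\Xi$ gives $f_1'/f_1=i(z+y_1b_-/s)$ and $f_2'/f_2=-i(z+\bar y_1b_+/s)$. Hence
\[
\diag(f_1,f_2)=(1+O(\eps))\exp\Big(iJ\int_0^\theta\ell(g)\,d\theta'\Big),\quad
\ell(g)=z+\frac{2gz+n_1}{2z^2+n_2-g+2\nu_0}.
\]
If $g$ is constant, take $\ell_*=\ell(g)$. In general, direct differentiation gives
\begin{equation}\label{cubic}
(g')^2=\mathcal F(g),\quad g''=\tfrac12\mathcal F'(g),\quad \mathcal F(g)=16n_0g-4g(g-n_2)^2-4n_1^2 .
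\end{equation}
Suppose that $g$ is not constant. Then $\mathcal F$ is positive at some positive point, while $\mathcal F(0)\le0$. So its roots satisfy $g_3\le0\le g_2<g_1$. The function $g$ either oscillates periodically between $g_2$ and $g_1$, or makes one excursion to $g_1$ and tends to $g_2$ in both directions. Over one period, or over $\RR$ in the second case,
\[
\int(g-g_2)\,d\theta=\int_{g_2}^{g_1}\frac{\sqrt{g-g_2}\,dg}{\sqrt{(g_1-g)(g-g_3)}}\le2\sqrt{g_1}=O(\sqrt\eps).
\]
Let $\ell_*$ be the mean of $\ell(g(\theta))$ over the period, or $\ell(g_2)$ in the second case. Since $|\ell(g)-\ell(g_2)|\le C(g-g_2)$, we obtain $\int_0^\theta\ell(g)\,d\theta'=\theta\ell_*+O(\sqrt\eps)$ for all $\theta$. This proves (\ref{floq}).

\subsection{The quasienergy and the multipliers}

We look for functions that have on each $\Gamma_a$ the form
\begin{equation}\label{form}
\nu_aF\ \ (a=\pm i),\qquad F_0+\nu_aF\ \ (a\text{ double}),\qquad F_0+F_1\ell_*+\nu_0F\ \ (a=0).
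\end{equation}
Here $F_0,F_1$ are constants, and $F$ is holomorphic in $D_a$ and continuous up to $\Gamma_a$. By (\ref{ext}), $p$ has this form, with $F_0=\mu(a)$ and $F_1=0$. We obtain the other functions by correcting $2\lambda\mu$ and $-i\log\rho_j$, where
\[
\rho_j=\frac{\mu_j\lambda+\lambda_j\mu}{\mu_j\lambda-\lambda_j\mu}=\frac{(\mu_j\lambda+\lambda_j\mu)^2}{\lambda^2-\lambda_j^2}.
\]
The function $\rho_j$ has zeros and poles only over $\pm\lambda_j$, and equals $1$ at $\mu=0$. It is inverted by $\mu\mapsto-\mu$ and by $\dagger$, and tends to $e^{2i\phi_j}$ as $\mu\sim\lambda\to\infty$. Moreover,
\begin{equation}\label{rho}
(s_j^0\rho_j)(\lambda_j)=r_j:=4\mu_j^2\lambda_j,\qquad \rho_k(\lambda_j)=1/\Theta_{jk}\quad(k\ne j).
\end{equation}

Let $\|\cdot\|_a$ be the sum of the moduli of the Fourier coefficients of a function on $\Gamma_a$. It is an algebra norm, and the Cauchy projections of the circle are bounded in it. For $h$ holomorphic in $D_a$ with $\|h\|_a<\infty$, define $\cE_ah$ by
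\begin{align*}
\mu\,\cE_ah&=(\nu_a-\mu)h &&(a=\pm i),\\
\mu\,\cE_ah&=(\nu_a-\lambda+\tau_a)F,\quad\text{where }\mu h=F_0+(\lambda-\tau_a)F &&(a\text{ double}),\\
\mu\,\cE_0h&=F_1(\ell_*-\lambda)+(\nu_0-\lambda^2)F,\quad\text{where }\mu h=F_0+F_1\lambda+\lambda^2F &&(a=0).
\end{align*}
Then $\mu(1+\cE_a)h$ has the form (\ref{form}). The norm of $\cE_a$ is $O(\eps_2)$, $O(\delta_a^2)$ and $O(\eps)$ in the three cases. The last case occurs only when $\eps_2\ge\eps$. So $\sum_a\|\cE_a\|=O(\eps_2)$, by (\ref{l2}).

We solve the following problem for a function $h$ holomorphic off $\Gamma$:
\begin{equation}\label{scalar}
h_a^0+e_a+h_{\rm out}=(1+\cE_a)(h_a^0+h_{\rm in})\quad\text{on every }\Gamma_a .
\end{equation}
The subscripts denote boundary values from outside and inside the discs. There are $N+1$ sets of data.
\begin{itemize}
\item For $h=h_0$, take $h_a^0=2\lambda$ and $e_a=0$.
\item For $h=h_j$ and $a\ne\pm\lambda_j$, take $i\mu h_a^0=\log\rho_j$ and $e_a=0$. The branches are chosen uniformly bounded, odd in $\mu$ at $\pm i$, and with $h^0_{\bar a}=(h^0_a)^\dagger$. At $a=\lambda_j$ take $i\mu h_a^0=\log(s_j^0\rho_j)$ and $i\mu e_a=\log(s_j/s_j^0)=O(\eps_2)$. At $-\lambda_j$ take the images of these $h^0_a,e_a$ under $\dagger$.
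\end{itemize}
In all cases $\|\cE_ah_a^0\|_a=O(\delta_a^2)$ on $\Lambda_s$. For $h_a^0=2\lambda$ this holds because the difference quotient $F$ of $2\lambda\mu$ is $O(|\mu|)$.

Write
\[
\cC\varpi(\lambda)=\frac1{2\pi i}\int_\Gamma\frac{\varpi(\lambda')\,d\lambda'}{\lambda'-\lambda},
\]
and seek $h=-\cC\varpi$, so that $h_{\rm out}-h_{\rm in}=\varpi$. Then (\ref{scalar}) becomes
\[
\varpi=\cE_a\big(h_a^0-(\cC\varpi)_{\rm in}\big)-e_a\quad\text{on }\Gamma_a .
\]
We have $\sup_a\|(\cC\varpi)_{\rm in}\|_a\le C\sum_a\|\varpi\|_a$. So the right side is a contraction in the norm $\sum_a\|\varpi\|_a$. The unique solution has norm $O(\eps_2)$, and $\|\varpi\|_a=O(\delta_a^2)$ on $\Lambda_s$. Thus $h=O(\eps_2)$ everywhere. By uniqueness $h^\dagger=h$, so the constants $F_0,F_1$ in (\ref{scalar}) are real at real $a$.

Next, $\lambda h=(2\pi i)^{-1}\int_\Gamma\varpi-\cC(\lambda'\varpi)$. Since $\delta_a=O(1/|a|)$ by Section \ref{inf}, the last term is at most a multiple of $\sum_a(1+|a|)^{-1}(1+|\lambda-a|)^{-1}$, which tends to $0$. So $\lambda h$ has a limit at infinity. This limit is real and $O(\eps_2)$.

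Outside the discs, define the quasienergy $q$, the multipliers $\varrho_j$, and their combination $f$:
\[
q=\mu(2\lambda+h_0),\qquad \varrho_j=\rho_je^{i\mu h_j},\qquad f=e^{i(px+qt)}\prod_j\varrho_j^{m_j},\quad m\in\ZZ^N .
\]
The function $f$ is inverted by $\mu\mapsto-\mu$ and by $\dagger$. Assume for now that all $\gamma_j\ne0$. Then (\ref{rho}) and (\ref{scalar}) give the following, with $F$ as in (\ref{form}).
\begin{enumerate}
\item[(a)] On $\Gamma_a$, for $a\in\Lambda_s$ or $a=\pm i$, $f=e^{i\theta_a+i\nu_aF}$. Here $\theta_{\pm i}=0$. For $a\in\Lambda_s$, $\theta_a$ is real and $\theta_a-\mu(a)x$ does not depend on $x$.
\item[(b)] On $\Gamma_0$, for critical $L$, $f=e^{i\theta_0+i\theta_*\ell_*+i\nu_0F}$ with $\theta_0,\theta_*$ real. The number $\theta_*=(2+O(\eps))t+O(|m|)$ is linear in $(t,m)$.
\item[(c)] On $\Gamma_j$, $f=\kappa_j(\gamma_j/s_j)^{m_j}e^{i\nu_jF}$, where
\[
\kappa_j^{-2}=e^{-ik_jx+\Omega_jt}\,(\gamma_j^2/\tilde r_j^2)^{m_j}\prod_{k\ne j}\tilde\Theta_{jk}^{2m_k}.
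\]
Here $\Omega_j=-2iF_0$ for the function $q$, $\tilde r_j=e^{iF_0}$ for $-i\log(s_j\varrho_j)$, and $\tilde\Theta_{jk}=e^{-iF_0}$ for $-i\log\varrho_k$. These numbers differ from $\sigma_j$, $r_j$, $\Theta_{jk}$ by $O(\eps_2)$.
\item[(d)] As $\mu\sim\lambda\to\infty$, $fe^{-i(\lambda x+2\lambda^2t)}\to e^{i\chi}$, where $\chi=\frac12\Omega_0t+2\sum m_j\tilde\phi_j$, $\Omega_0=2+2\lim\lambda h_0$ and $\tilde\phi_j=\phi_j+\frac12\lim\lambda h_j$.
\end{enumerate}
Finally, with the constants $b_\pm$ of the point $\lambda_j$, put
\begin{equation}\label{xi}
\xi_j=-b_-/r_j,\qquad \eta_j=b_+r_j/\tilde r_j^2,\qquad\text{so that}\quad \xi_j\eta_j=\gamma_j^2/\tilde r_j^2 .
\end{equation}
All the constants of Theorem \ref{t1} are now defined. They satisfy (\ref{const}), by (\ref{bpm}) and $2\lambda_jr_j=-\sigma_j^2/2$.

\section{The solution for all times}

Fix any $t\in\RR$ and $m\in\ZZ^N$, and let $\zeta,\vartheta$ be given by (\ref{param}). We shall prove that
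\begin{equation}\label{key}
\|u(\cdot,t)-e^{i\vartheta}\cA(\cdot;\zeta)\|\le C\delta,\qquad
\delta:=\eps_1+\sum_{j\ \rm recurrent}|\xi_j\eta_j|\big(|\zeta_j|+|\zeta_j|^{-1}\big),
\end{equation}
and the same in the supremum norm with $C=C(L,\|v\|_{H^1})$. The function $\cA$ is bounded, and $u$ is bounded in the respective norm by conservation of mass and energy. So we may assume that $\delta$ is small.

\subsection{The comparison matrix}

The matrix
\[
\Upsilon=\prod_j\frac{\mu_j\lambda I-\lambda_jK}{\lambda+\lambda_j}
\]
commutes with $S_0$. It satisfies $\Upsilon^\dagger\Upsilon=I$, $\det\Upsilon=\det T$ and $\Upsilon(\infty)=e^{i\phi_*J}$, where $\phi_*=\sum\phi_j$. Its eigenvalues $\upsilon_\pm$ on $e_\pm$ have the ratio $\upsilon_-/\upsilon_+=\prod\rho_k$. Outside the discs put
\[
X=T\Upsilon^{-1},\qquad Y=\Phi f^{-S}G,\qquad R=e^{-i\vartheta J/2}YX^{-1}.
\]
These matrices are single valued and have determinant $1$, and $R^\dagger R=I$. By (\ref{bloch}) and (d), $Y\to e^{i\chi J}$ at infinity. Since $\vartheta=2\chi+2\phi_*$, we get $R\to I$ as $\lambda\to\infty$ outside the discs.

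We now define $R$ inside each disc, as a holomorphic invertible matrix continuous up to the boundary, and estimate the jump $W=R_{\rm in}^{-1}R_{\rm out}$. The matrices $X^{\pm1}$ are uniformly bounded on $\Gamma$, and holomorphic in all the discs except those at $\pm\lambda_j$. In cases 1 and 2 we define $Y$ inside the disc and keep the formula for $R$.

\textbf{1. The stable points and $\pm i$.} By (a), $Y_{\rm out}=\Phi e^{-iFA_a}Ge^{-i\theta_aS_0}$. Put $Y_{\rm in}=\Phi e^{-iFA_a}e^{-i\theta_aS_0}$. Because $\theta_a$ is real,
\begin{equation}\label{Ws}
W=Xe^{i\theta_aS_0}Ge^{-i\theta_aS_0}X^{-1}=I+O(\delta_a).
\end{equation}

\textbf{2. The fourfold point.} By (b) and (\ref{D}),
\[
Y_{\rm out}H_0=\Phi e^{-iFA_0}H\hat G(0)e^{-i(\theta_0+\theta_*\ell_*)J}D .
\]
Put
\begin{equation}\label{Y0}
Y_{\rm in}H_0=\Phi e^{-iFA_0}H\,\Xi(\theta_*)^{-1}e^{-i\theta_0J}.
\end{equation}
Since $\theta_0$ is real, (\ref{floq}) gives $W=I+O(\sqrt\eps)$.

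\textbf{3. The unstable points.} Consider $a=\lambda_j$, and omit the index on $\gamma,s,s^0,\kappa$. By (\ref{s}), $(\gamma/s)^S=(dI-A_j)/\gamma$ is holomorphic in $D_j$, with determinant $1$. Put $b=b_-\kappa^{-2}$. By (c) and (\ref{xi}),
\begin{equation}\label{b}
\zeta_je^{-ik_jx}=-\frac b{r_j}\prod_{k\ne j}\Theta_{jk},\qquad |\gamma|^2\big(|b|+|b|^{-1}\big)=O(\delta).
\end{equation}
By (c) and (\ref{D}), $Y_{\rm out}H_0=Y_jE_jD$, where
\[
Y_j=\Phi\Big(\frac{dI-A_j}{\gamma}\Big)^{-m_j}e^{-iFA_j}H\kappa^{-J},\qquad
E_j=\kappa^J\hat G\kappa^{-J}=\mat1{\gamma^2/(bs)}{b/s}1 .
\]
The matrix $Y_j$ is holomorphic and invertible in $D_j$. Similarly, write
\[
XH_0=X_jE_j^0,\qquad E_j^0=\mat10{b/s^0}1 .
\]
The columns of $X_j$ are
\[
\frac1{\upsilon_+}T\Big(e_+-\frac{b}{s^0\prod_k\rho_k}\,e_-\Big)\qquad\text{and}\qquad\frac1{\upsilon_-}Te_- .
\]
In $D_j$ the function $\upsilon_-$ has no zero, and $\upsilon_+$ has only a simple zero at $\lambda_j$. At that point the vector in parentheses is $\psi_j$, by (\ref{rho}) and (\ref{b}), and $T(\lambda_j)\psi_j=0$ by (\ref{Tprop}). So $X_j$ is holomorphic, and $\det X_j=\det H_0\ne0$.

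If $|b|\le1$, then $E_j-E_j^0=O(\delta)$ and $(E_j^0)^{-1}=O(1)$ on $\Gamma_j$. If $|b|>1$, we replace $E_j$ and $E_j^0$ by
\[
\mat0{1/b}{-b}{2d}E_j=\mat{1/s}{1/b}{b\gamma^2/s^2}{s},\qquad
\mat0{1/b}{-b}{s^0}E_j^0=\mat{1/s^0}{1/b}0{s^0}.
\]
The left factors are entire with determinant $1$, and we absorb their inverses into $Y_j$ and $X_j$. By (\ref{s}) and (\ref{b}), the same two estimates then hold. In either case put $R_{\rm in}=e^{-i\vartheta J/2}Y_jX_j^{-1}$. Then
\[
W=(XH_0)(E_j^0)^{-1}E_jD\,(XH_0)^{-1}=I+O(\delta).
\]
In the disc at $-\lambda_j$ define $R=(R^\dagger)^{-1}$. The jump there is $(W^\dagger)^{-1}=I+O(\delta)$.

Together with (\ref{l2}), the three cases give, uniformly in $x$,
\begin{equation}\label{W}
\|W-I\|_{L^\infty(\Gamma)}+\|W-I\|_{L^2(\Gamma)}\le C\delta .
\end{equation}

\subsection{The estimate of the error}

Since $R\to I$ outside the discs, $R_{\rm out}$ is bounded on $\Gamma$, and so is $R_{\rm in}=R_{\rm out}W^{-1}$. Cauchy's formula on large circles passing between the discs gives
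\begin{equation}\label{R}
R=I-\cC\big(R_{\rm in}(W-I)\big).
\end{equation}
The map $\varpi\mapsto(\cC\varpi)_{\rm in}$ is bounded on $L^2(\Gamma)$. Indeed, from one circle to itself it is the Riesz projection. Between $\Gamma_a$ and $\Gamma_{a'}$ its kernel is a multiple of $(a-a')^{-1}+O(|a-a'|^{-2})$. The matrix $((a-a')^{-1})_{a\ne a'}$ is bounded on $\ell^2$ for any uniformly separated set of real points \cite{MV}, and only finitely many points of $\Lambda$ are not real.

So (\ref{R}) shows that $\|R_{\rm in}-I\|_{L^2(\Gamma)}$ is finite and, by (\ref{W}), at most $C\delta(1+\|R_{\rm in}-I\|_{L^2(\Gamma)})$. Hence it is $O(\delta)$. By the Cauchy--Schwarz inequality, $R=I+O(\delta)$ at distance at least $r$ from $\Gamma$. For $\lambda=iy$, $y\ge3$, the same inequality gives
\[
R-I=O(\delta y^{-1/2}),\qquad \lambda(R-I)=-\lambda\,\cC(W-I)+O(\delta^2).
\]

Put $\tilde S=XS_0X^{-1}=TS_0T^{-1}=-J+O(1/\lambda)$. By (\ref{darboux}), $\lambda\tilde S_{12}\to\cA$. Also $\Phi S\Phi^{-1}=YS_0Y^{-1}$. So (\ref{recon}) gives
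\begin{equation}\label{lim}
e^{-i\vartheta}u-\cA=\lim_{y\to\infty}\lambda\,(R\tilde SR^{-1}-\tilde S)_{12}.
\end{equation}
Since $R\tilde SR^{-1}-\tilde S=[R-I,\tilde S]R^{-1}$, the expression under the limit is $-2\lambda\,\cC(W_{12})+O(\delta)$. The finitely many circles with $a\notin\Lambda_s$ contribute $O(\delta)$. On the others $Xe^{i\theta_aS_0}=e^{-i(\theta_a+\phi_*)J}+O(1/|a|)$, so (\ref{Ws}) gives
\[
W_{12}=e^{-2i(\theta_a+\phi_*)}G_{12}+O(\delta_a/|a|).
\]
By (\ref{l2}), $\sum_{\Lambda_s}\delta_a/|a|=O(\eps)$. Thus, uniformly in $x$ and $y\geq3$, the expression under the limit in (\ref{lim}) equals
\begin{equation}\label{series}
\sum_{a\in\Lambda_s}e^{-2i(\theta_a+\phi_*)}I_a+O(\delta),\qquad
I_a=\frac i\pi\int_{\Gamma_a}\frac{\lambda\,G_{12}(\lambda')}{\lambda'-\lambda}\,d\lambda'=O(\delta_a).
\end{equation}
The numbers $I_a$ do not depend on $x$. By (a), the sum is a Fourier series with the distinct frequencies $-2\mu(a)\in(2\pi/L)\ZZ$. Its $L^2$ norm is $O(\eps)$ by (\ref{l2}). Fatou's lemma now proves (\ref{key}).

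For the supremum norm, (\ref{G}) and $S_0=-J+O(1/|a|)$ give on $\Gamma_a$
\[
G_{12}=\frac{(M-M_0)_{12}}{2i\sin\mu L}+O(\delta_a^2+\delta_a/|a|).
\]
Taking the residue at $a$, we get $I_a=O(|M_{12}(a)|+\delta_a^2+\delta_a/|a|)$. By (\ref{l1}), $\sum|I_a|\le C(L,\|v\|_{H^1})\eps$. So (\ref{lim}) and (\ref{series}) give the pointwise form of (\ref{key}).

\subsection{Arbitrary data and the choice of the counter}\label{end}

We now remove the assumptions that $v$ is smooth and all $\gamma_j\neq0$. Fix a trigonometric polynomial $v_*$ in the unit ball with all $\alpha_j\beta_j\ne0$. By (\ref{bpm}), it has all $\gamma_j\ne0$ for small $\eps$. On the segment from any smooth $v$ to $v_*$, the product $\prod\gamma_j^2$ is real analytic, so it has finitely many zeros. Hence every $v$ in the unit ball is an $L^2$ limit of data in that ball for which (\ref{key}) has been proved. If $v\in H^1$, the limit can be taken in $H^1$.

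Pass to a subsequence along which all the constants converge. The limits satisfy (\ref{const}). Fix $t$ and $m$, with $m_j$ frozen as in item 4 for the modes that are not recurrent in the limit. The contribution of such a mode to $\delta$ is at most a constant times
\[
|\xi_j|^{m_j+2}|\eta_j|^{m_j+1}+|\xi_j|^{-m_j}|\eta_j|^{1-m_j},
\]
which tends to $0$ in both frozen cases. By continuity of the flow, (\ref{key}) holds for $v$, and so does its pointwise form if $v\in H^1$.

The linear system in item 5 has diagonal entries $\log|\xi_j\eta_j|\le2\log\eps+C$ and bounded off-diagonal entries. So its matrix has an inverse, of norm $O(1/|\log\eps|)$. After rounding, each recurrent mode satisfies
\[
\big|\log|\zeta_j(t,m(t))|\big|\le\tfrac12\big|\log|\xi_j\eta_j|\big|+C .
\]
Its contribution to $\delta$ is at most $C|\xi_j\eta_j|^{1/2}=O(\eps)$. Hence $\delta=O(\eps_1)$ for every $t$, and Theorem \ref{t1} is proved.

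\section{The elementary formulas and the limits of their accuracy}

\subsection{Proof of Theorem \ref{t2}}

Here the constants may depend on $c_*$. We may assume that $E(t)\le1$. Let $m_j=\lfloor w_j(t)\rfloor$. Since $\cB=2(\log\eps)I+O(1)$, we have $|m|\le C(1+|t|/|\log\eps|)$, and
\begin{equation}\label{logz}
\log|\zeta_j^0|=\sum_k\cB_{jk}\big(m_k+\tfrac12-w_k\big)=(2m_j+1-2w_j)\log\eps+O(1).
\end{equation}
By (\ref{const}), $\xi_j/\xi_j^0$ and $\eta_j/\eta_j^0$ are $1+O(\eps)$. So all modes are recurrent, and
\[
\big|\log(\zeta_j/\zeta_j^0)\big|+|\vartheta-\vartheta^0|\le C\big(\eps(1+|m|)+\eps_2|t|\big)\le CE(t).
\]
With (\ref{logz}), this gives $|\zeta_j|^{\pm1}\le C/\eps$, so $\delta=O(\eps_1)$ in (\ref{key}). The spherical distance from $\zeta_j$ to $\zeta_j^0$ is $O(E(t))$, and $\cA$ is Lipschitz for this distance. This proves the first estimate.

If $w_j-m_j<(1-\pp)/2$, then (\ref{logz}) gives $|\zeta_j^0|\le C\eps^\pp$. If $w_j-m_j>(1+\pp)/2$, it gives $|\zeta_j^0|^{-1}\le C\eps^\pp$. So $u^0_\pp-u^0=O(\eps^\pp)$ pointwise, and the second estimate follows.

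\subsection{Proof of Theorem \ref{t3}(i)}

The monodromy matrix of a point of $\mathcal M$ is $M_0$ conjugated by $e^{i\vartheta J/2}T|_{x=0}$. So it equals $M_0(a)=\pm I$ at each $a\in\Lambda_s$. If $L$ is critical, then $M_0=\pm I+O(\lambda^2)$, so its $\lambda$-derivative also vanishes at $0$. The values at $a$ and the derivative at $0$ are Lipschitz functions of the potential. It is therefore enough to show that $u(\cdot,t)$ violates one of these conditions by at least $c\eps_1$.

If $L$ is not critical, take $v=\cos k_nx$ with $\pi n>L$, and $a\in\Lambda_s$ with $2\mu(a)=k_n$. Then $\int_0^LB_{12}\,dx\ne0$ in (\ref{Psi}). So $|M(a)-M_0(a)|\ge c\eps$, as required.

If $L$ is critical, take a trigonometric polynomial with $c_0=0$, all $\alpha_j\beta_j\ne0$, and $c_{N+1}\ne\overline{c_{-N-1}}$. Then $\int_0^LB_{12}\,dx\ne0$ at $a=0$. As in the derivation of (\ref{bpm}), it follows that $|y_0|\ge c\eps$ at $\theta=0$. Hence $n_0\ge c\eps^2$, while $n_1,n_2=O(\eps^2)$ by (\ref{centres}). In (\ref{cubic}) we find
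\[
g''(0)=8n_0+O(\eps^4)>0,\qquad \mathcal F(\sqrt{n_0})=12n_0^{3/2}+O(\eps^4)>0 .
\]
So $g$ is not constant, and it reaches the value $g_1>\sqrt{n_0}\ge c\eps$. Also $g'=O(\eps^{3/2})$.

By (b) and Section \ref{end}, $\theta_*(t,m(t))$ is piecewise linear, has jumps $O(1)$, and tends to $\pm\infty$ with $t$. It therefore passes within $O(1)$ of a maximum point of $g$. At such a time $|y_1(\theta_*)|\ge c\sqrt\eps$. By (\ref{Y0}), at $x=0$,
\[
\Phi M\Phi^{-1}=\Delta I+\frac{i\sin pL}{\nu_0}\,\mathcal Y\hat A(\theta_*)\mathcal Y^{-1},\qquad
\mathcal Y=e^{i\vartheta J/2}RXH_0e^{i\theta_0J}.
\]
For $|\lambda|\le r$, the scalar factor and $\mathcal Y$ are holomorphic and uniformly bounded together with their inverses. At $\lambda=0$ we have $\Delta'=O(\eps)$, $\hat A(\theta_*)=O(\eps)$ and $|\partial_\lambda\hat A(\theta_*)|\ge|y_1(\theta_*)|$. So the derivative of the monodromy matrix of $u(\cdot,t)$ at $0$ has norm at least $c\sqrt\eps$, as required.

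\subsection{Proof of Theorem \ref{t3}(ii)}

Here $N=1$, $\eps_2=\eps^2$ and $\alpha_1\beta_1=\sin^2\phi_1$. Write $k=k_1=2\mu_1$. We compute $\gamma_1^2$ to the next order. In (\ref{Psi}) at $a=\lambda_1$, substitute $\Psi=e^{i\eps\varphi J}\tilde\Psi$, where
\[
\varphi=\frac{1}{\mu_1k}\big(\sin kx+\tfrac12\sin2kx\big),\qquad \varphi'=v/\mu_1 .
\]
This does not change $\Psi(L)$. It removes the diagonal of $B$, and leaves the off-diagonal entries $-(\lambda_1/\mu_1)ve^{\mp i(kx+2\eps\varphi)}$. Since $v$ is even and $\varphi$ is odd,
\[
\int_0^Lve^{\mp i(kx+2\eps\varphi)}dx=\frac L2-2\eps\int_0^Lv\varphi\sin kx\,dx+O(\eps^2)=\frac L2\Big(1+\frac\eps{k^2}\Big)+O(\eps^2).
\]
Only the even terms of the iterated integral series of $\tilde\Psi$ contribute to its trace. The trace of the second term is $-\eps^2$ times the product of the integrals of the two off-diagonal entries. Hence
\[
1-\Delta(\lambda_1)^2=\frac{\eps^2}4\Big(\frac{L\lambda_1}{\mu_1}\Big)^2\Big(1+\frac{2\eps}{k^2}\Big)+O(\eps^4).
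\]
On the other hand, (\ref{disc}), (\ref{centres}) and the maximum principle give
\[
\frac{1-\Delta^2}{\nu_1^2}=\frac{\sin^2\mu L}{(\lambda-\lambda_1)^2}+O(\eps^2)\quad\text{in }D_1 .
\]
So $1-\Delta(\lambda_1)^2=-(L\lambda_1/\mu_1)^2\gamma_1^2+O(\eps^4)$. Comparing the two expressions and using (\ref{xi}), we obtain
\[
\xi_1\eta_1=\xi_1^0\eta_1^0\big(1+2\eps/k^2+O(\eps^2)\big).
\]

Take $t=t_n$ and $m=n$. Then $|\zeta_1^0|=1$, and $t_n$ is comparable to $n|\log\eps|$. Therefore
\[
\log(\zeta_1/\zeta_1^0)=2\eps n/k^2+O(\eps+n\eps^2|\log\eps|),\qquad \vartheta-\vartheta^0=O(n\eps^2|\log\eps|).
\]
For $n\le c/\eps$ we have $\delta=O(\eps)$ in (\ref{key}). The $y$-derivative of (\ref{akh}) at $y=0$ has modulus at least $\frac12\sin2\phi_1$ for every $x$. Hence
\[
\|u(\cdot,t_n)-u^0(\cdot,t_n)\|\ge\frac{\sin2\phi_1}{k^2}\,\eps n-C\big(\eps+n\eps^2|\log\eps|+\eps^2n^2\big).
\]
If $n$ is large, and $\eps$ and $\eps n$ are small, the right side is at least a constant times $\eps n$. This proves Theorem \ref{t3}.

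\end{document}
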